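\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\EE}{\mathbb E}
\newcommand{\RX}{\left]-\infty,+\infty\right]}
\newcommand{\scal}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\rr}{\overrightarrow{r}}
\newcommand{\lr}{\overleftarrow{r}}
\newcommand{\rt}{\overrightarrow{\theta}}
\newcommand{\lth}{\overleftarrow{\theta}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
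\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\begin{document}

\title{Chebyshev centers, uniform normal structure,\\ and superreflexivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
By theorems of Jung, Garkavi, and Klee, a set of diameter $1$ in a Hilbert space lies in a ball of radius $1/\sqrt2$ centered in its closed convex hull. A Banach space in which this holds with some fixed radius less than $1$ is said to have uniform normal structure. Such spaces have been known since 1984 to be reflexive.

We prove two main results. First, every Banach space with uniform normal structure is superreflexive. This answers a long-standing question and shows that uniform normal structure passes to ultrapowers with the same constant. Second, a Jung inequality for the right or the left Bregman distance of a convex function also forces superreflexivity, provided that the function is nondegenerate at one point. In both settings we show that, without superreflexivity, the trivial bound for sets of $n$ points cannot be improved for any $n$.
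\end{abstract}

\section{Introduction}

Our standing assumption is that
\begin{equation}
\boxed{\text{$X\neq\{0\}$ is a real Banach space with dual $X^*$ and closed unit ball $B_X$.}}
\end{equation}
The \emph{farthest-distance function} of a nonempty bounded set $C\subseteq X$ is $F_C(x)=\sup_{c\in C}\|x-c\|$. Its minimizers are the \emph{Chebyshev centers} of $C$. In a Hilbert space, the center lies in the closed convex hull of $C$, by the theorem of Garkavi and Klee \cite{Garkavi,Klee}. Moreover, the minimal value of $F_C$ is at most $\diam C/\sqrt2$, by the dimension-free form of Jung's inequality \cite{Jung}. The following constants measure how much of these two facts survives in $X$.

\begin{definition}[uniform normal structure]
Set $r(C)=\inf_{x\in\conv C}F_C(x)$. Let $\theta(X)$ be the least constant such that
\begin{equation}\label{e:jung}
r(C)\le\theta(X)\diam C
\end{equation}
for all nonempty bounded $C\subseteq X$. For $n\ge2$, let $\theta_n(X)$ be the least such constant for sets of at most $n$ points. The space $X$ has \emph{uniform normal structure} if $\theta(X)<1$. It has \emph{normal structure} if $r(C)<\diam C$ whenever $0<\diam C<+\infty$.
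\end{definition}

Thus $2\theta(X)$ is the self-Jung constant of Approximation Theory \cite{AT,Amir}, and $1/\theta(X)$ is Bynum's normal structure coefficient \cite{Bynum}. Taking the barycenter as center gives the trivial bound
\begin{equation}\label{e:trivial}
\theta_n(X)\le 1-\tfrac1n.
\end{equation}
The restriction to centers in $\conv C$ matters: in $\ell_\infty$, every bounded set lies in a ball whose radius is half its diameter.

Uniform normal structure was introduced by Gillespie and Williams \cite{GW} and is a standard hypothesis in Metric Fixed Point Theory. Finite-dimensional, uniformly convex, and uniformly smooth spaces have it. All of these are \emph{superreflexive}, which means that every Banach space finitely representable in them is reflexive. (A space $Y$ is \emph{finitely representable} in $X$ if each finite-dimensional subspace of $Y$ embeds linearly in $X$ with distortion arbitrarily close to $1$.)

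Bae \cite{Bae} and Maluta \cite{Maluta} proved that uniform normal structure implies reflexivity. Amir \cite{Amir} showed that $\theta(X)$ is determined by finite sets when $X$ is reflexive. The question \emph{whether uniform normal structure implies superreflexivity} dates from that period and, to our knowledge, has remained open; see \cite{AK,Amir,Prus} for background. The difficulty is that the proofs of reflexivity use infinite sets, which finite representability does not preserve. Truncating such a set need not help. For instance, the summing basis of $c_0$ has $r(C)=\diam C=1$, whereas its first $n\ge2$ terms have $r(C)=\frac12$. Nor is it enough that uniform normal structure excludes almost isometric copies of $\ell_1^n$ for large $n$, because James \cite{James74} found a nonreflexive space that excludes them too.

\emph{Our first main result answers the question affirmatively.} Theorem~\ref{t:norm} shows that if $X$ is not superreflexive, then equality holds in \eqref{e:trivial} for every $n$.

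We also treat Bregman distances, for which we assume that
\begin{equation}\label{e:f}
\boxed{\begin{array}{c}
\text{$f\colon X\to\RX$ is convex, lower semicontinuous,}\\
\text{and G\^ateaux differentiable on $U:=\operatorname{int}\dom f\neq\varnothing$.}
\end{array}}
\end{equation}

\begin{definition}[Bregman radii and Jung constants]
For $x\in X$ and $y\in U$, set $D(x,y)=f(x)-f(y)-\scal{x-y}{\nabla f(y)}$. For a nonempty finite set $C\subseteq U$, set
\[
\rr(C)=\inf_{x\in X}\max_{c\in C}D(x,c),\qquad
\lr(C)=\inf_{x\in U}\max_{c\in C}D(c,x),
\]
and $\diam_DC=\max_{c,c'\in C}D(c,c')$. Let $\rt_n(f)$ be the least nonnegative constant such that $\rr(C)\le\rt_n(f)\diam_DC$ whenever $C$ has at most $n$ points, and let $\rt(f)=\sup_n\rt_n(f)$. Define $\lth_n(f)$ and $\lth(f)$ likewise from $\lr$.
\end{definition}

Smallest enclosing Bregman balls are used in Machine Learning \cite{Nielsen,NN}. For Legendre functions on $\RR^J$, Bauschke, Macklem, Sewell, and Wang \cite{BMSW} proved that the right center of a compact set is unique, and that its gradient is a convex combination of the gradients of its farthest points; see also \cite{BMW}. The Garkavi--Klee theorem therefore has a Bregman counterpart, and we ask when Jung's inequality has one. We need a condition that ties $D$ to the norm.

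\begin{definition}[regular point]
A point $x_0\in U$ is \emph{regular} if $f$ is Fr\'echet differentiable at $x_0$ and totally convex there \cite{BI}, i.e., $\inf_{\|x-x_0\|=t}D(x,x_0)>0$ for every $t>0$.
\end{definition}

For a Legendre function on $\RR^J$, all points of $U$ are regular. On any smooth Banach space, the origin is regular for $\|\cdot\|^q$ when $q>1$.

\emph{Our second main result is that a Bregman Jung inequality forces superreflexivity as well.} Theorem~\ref{t:bregman} shows that if $X$ is not superreflexive and $f$ has a regular point, then $\rt_n(f)=\lth_n(f)=1-\frac1n$ for every $n$. Here the centers are not confined to $\conv C$, and $f$ need not have full domain.

Both results rest on Proposition~\ref{p:core}. Its proof uses the spreading and averaging technique of Brunel and Sucheston \cite{BS}. It also uses long interlaced sums, a device that goes back to James \cite{James64} and to Sch\"affer and Sundaresan \cite{SS}. The additional observation concerns $n$ interlaced sums. The difference of two of them, and the difference between one of them and the mean of the others, are alternating sums of the same length, up to a bounded error.

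Section~\ref{s:aux} contains the tools. Norms are treated in Section~\ref{s:norm} and Bregman distances in Section~\ref{s:bregman}. In Section~\ref{s:examples} we compute the dimension-free Jung constant of every separable Bregman distance.

\section{Auxiliary Results}\label{s:aux}

Besides Ramsey's theorem and the minimax theorem, we use three classical facts.

\begin{fact}[James]\label{f:James}
\emph{(See \cite{James72} and \cite[Chapter~11]{PisierBook}.)}
A Banach space $Z$ is superreflexive if and only if $Z^*$ is. If $Z$ is not superreflexive, then for every $m$ there are $z_1,\dots,z_m\in B_Z$ and $y_1,\dots,y_m\in B_{Z^*}$ such that
\begin{equation}\label{e:James}
\scal{z_l}{y_k}=\tfrac12\ \text{ if } k\le l,\qquad
\scal{z_l}{y_k}=0\ \text{ if } k>l.
\end{equation}
\end{fact}

\begin{fact}[Enflo--Pisier]\label{f:Pisier}
\emph{(See \cite{Enflo,Pisier}.)}
Every superreflexive space has an equivalent norm whose modulus of convexity is at least $c\,t^q$ for $0<t\le2$, where $c>0$ and $q<+\infty$.
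\end{fact}

\begin{fact}[Br{\o}ndsted--Rockafellar]\label{f:BR}
\emph{(See \cite{BR}.)}
The range of $\partial f$ is norm dense in the domain of the Fenchel conjugate $f^*$.
\end{fact}

Let $c_{00}$ be the space of finitely supported real sequences $a=(a(l))_{l\ge1}$, with unit vectors $e_l$. We write $a\prec b$ if every index in the support of $a$ is smaller than every index in the support of $b$. A \emph{probability vector} is a nonnegative element of $c_{00}$ whose entries sum to $1$.

\begin{definition}[James functional]
A sublinear function $p\colon c_{00}\to\RR$ is a \emph{James functional} if there are $\sigma,L>0$ such that
\begin{equation}\label{e:JF}
(\forall a\in c_{00})\quad \sigma\max_{k\ge1}\sum_{l\ge k}a(l)\le p(a)\le L\|a\|_1.
\end{equation}
It is \emph{spreading} if $p(a)$ depends only on the ordered list of the nonzero entries of $a$.
\end{definition}

A James functional is nonnegative and $L$-Lipschitz for $\|\cdot\|_1$. We do not require $p(-a)=p(a)$, because in Section~\ref{s:bregman} the functional will be a directional derivative. The next two lemmas adapt arguments of \cite{BS} to this setting.

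\begin{lemma}\label{l:spread}
For every James functional $p$ there is a spreading James functional $P$ with the following property. Given a finite set $A\subseteq c_{00}$ and $\eta>0$, there is a linear map $T\colon c_{00}\to c_{00}$ such that $|p(Ta)-P(a)|<\eta$ for all $a\in A$.
\end{lemma}
\begin{proof}
By Ramsey's theorem and diagonalization, there is an infinite set $M\subseteq\NN$ such that, for every finite rational list $(a(1),\dots,a(m))$, the numbers $p(\sum_l a(l)e_{k_l})$ converge as $k_1\to\infty$ with $k_1<\dots<k_m$ in $M$. Since $p$ is Lipschitz, the same holds for real lists. Call the limit $P(a)$. It does not change when zeros are inserted in the list, and it inherits sublinearity and \eqref{e:JF}. Finally, let $Te_l=e_{k_l}$, where $k_1<k_2<\cdots$ enumerates a sufficiently remote tail of $M$.
\end{proof}

For integers $R,k\ge1$, set
\[
w_k^R=\frac1R\sum_{l=(k-1)R+1}^{kR}e_l.
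\]

\begin{lemma}\label{l:average}
Let $P$ be a spreading James functional.
\begin{enumerate}
\item If $a\prec b\prec c$ and the entries of $b$ sum to $0$, then $P(a+c)\le P(a+b+c)$. Here $a$ or $c$ may be zero.
\item If $u_1\prec\dots\prec u_m$ are probability vectors and $s_1,\dots,s_m\in\{-1,1\}$, then
\[
\limsup_{R\to\infty}P\Big(\sum_{k=1}^m s_kw_k^R\Big)\le P\Big(\sum_{k=1}^m s_ku_k\Big).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $S$ be the right shift and set $A_R=\frac1R\sum_{j=0}^{R-1}S^j$. We have $\|A_Re_l-w_1^R\|_1\le2(l-1)/R$. Hence
\begin{equation}\label{e:AR}
(\forall b\in c_{00})\quad \Big\|A_Rb-\Big(\sum_l b(l)\Big)w_1^R\Big\|_1\to0\quad\text{as }R\to\infty.
\end{equation}

(i): We may assume $b\ne0$. For $0\le j<R$, the vector $a+S^jb+S^Rc$ has the same list of nonzero entries as $a+b+c$. Averaging over $j$ gives $P(a+A_Rb+S^Rc)\le P(a+b+c)$. Now use $P(a+S^Rc)=P(a+c)$ and \eqref{e:AR}.

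(ii): For $0\le j<R$, the vector $\sum_ks_kS^{(k-1)R+j}u_k$ has the same list of nonzero entries as $\sum_ks_ku_k$. Averaging over $j$ gives
\[
P\Big(\sum_ks_kS^{(k-1)R}A_Ru_k\Big)\le P\Big(\sum_ks_ku_k\Big).
\]
Since $S^{(k-1)R}w_1^R=w_k^R$, the claim follows from \eqref{e:AR}.
\end{proof}

Given vectors $a_1,\dots,a_n$, we write $\widehat a_i=\frac1{n-1}\sum_{j\ne i}a_j$, where $j$ ranges over $\{1,\dots,n\}$.

\begin{proposition}\label{p:core}
Let $p$ be a James functional, let $n\ge2$, and let $\varepsilon\in\left]0,1\right[$. Then there are $a_1,\dots,a_n\in c_{00}$ such that
\begin{equation}\label{e:core}
(\forall i,j)\quad p(a_i-a_j)<1\quad\text{and}\quad p(a_i-\widehat a_i)>1-\varepsilon.
\end{equation}
\end{proposition}
\begin{proof}
Since \eqref{e:core} consists of finitely many strict inequalities, Lemma~\ref{l:spread} allows us to replace $p$ by a spreading James functional $P$. By homogeneity, we may assume $L=1$, and it suffices to find $a_1,\dots,a_n$ and $\rho>0$ with
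\begin{equation}\label{e:goal}
(\forall i,j)\quad P(a_i-a_j)\le\rho\quad\text{and}\quad P(a_i-\widehat a_i)>(1-\varepsilon)\rho.
\end{equation}
For $N\ge1$, set
\begin{equation}\label{e:alpha}
\alpha_N=\inf P(u_1-u_2+\dots+u_{2N-1}-u_{2N}),
\end{equation}
where the infimum is over all probability vectors $u_1\prec\dots\prec u_{2N}$. Once $N$ is chosen, Lemma~\ref{l:average}(ii) and the spreading property provide $R$ such that the vectors $w_k:=w_k^R$ satisfy
\begin{equation}\label{e:w}
P(w_{k_1}-w_{k_2}+\dots+w_{k_{2N-1}}-w_{k_{2N}})\le\alpha_N+1
\quad\text{if }k_1<\dots<k_{2N}.
\end{equation}

\emph{Case 1: $(\alpha_N)$ is unbounded.}
Choose $N$ with $\alpha_N-2>(1-\varepsilon)(\alpha_N+3)$. For every $i\ge1$, set
\[
a_i=\sum_{k=0}^{N-1}w_{kn+i}.
\]
Then $a_{j+n}-a_j=w_{Nn+j}-w_j$, so that
\begin{equation}\label{e:wrap}
\|a_{j+n}-a_j\|_1=2.
\end{equation}
Fix $i\in\{1,\dots,n\}$. If $i<j<i+n$, then the terms of $a_i$ and $a_j$ interlace, and \eqref{e:w} gives $P(a_i-a_j)\le\alpha_N+1$. On the other hand,
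\[
a_i-\frac1{n-1}\sum_{j=i+1}^{i+n-1}a_j
=\sum_{k=0}^{N-1}\Big(w_{kn+i}-\frac{w_{kn+i+1}+\dots+w_{kn+i+n-1}}{n-1}\Big)
\]
is one of the alternating sums in \eqref{e:alpha}. The value of $P$ at this vector is therefore at least $\alpha_N$.

Replace each index $j>n$ among $i+1,\dots,i+n-1$ by $j-n$. The resulting indices form the set $\{1,\dots,n\}\smallsetminus\{i\}$. By \eqref{e:wrap}, we obtain
\[
P(a_i-a_j)\le\alpha_N+3\quad(1\le j\le n),\qquad P(a_i-\widehat a_i)\ge\alpha_N-2.
\]
Thus \eqref{e:goal} holds with $\rho=\alpha_N+3$.

\emph{Case 2: $\alpha:=\sup_N\alpha_N<+\infty$.}
Choose an integer $Q\ge1$ with $(1-\varepsilon)^Q(2\alpha+4)<\sigma$. Take $N=2^Q$ and set $v_k=w_{2k-1}-w_{2k}$.

Let $I$ be a set of $N$ indices. Then $P(\sum_{k\in I}v_k)\le\alpha+1$ by \eqref{e:w}. The vector $-\sum_{k\in I}v_k$ takes the form in \eqref{e:w} once its first block is moved to the right of all the others. This changes it by $2$ in $\|\cdot\|_1$, so $P(-\sum_{k\in I}v_k)\le\alpha+3$. By Lemma~\ref{l:average}(i), both bounds hold also when $I$ has fewer than $N$ elements. Hence the numbers
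\[
\beta_m=\max_{s_k=\pm1}P\Big(\sum_{k=1}^ms_kv_k\Big)
\]
satisfy $\beta_N\le2\alpha+4$. They are nondecreasing by Lemma~\ref{l:average}(i), and $\beta_1\ge P(-v_1)\ge\sigma$ by \eqref{e:JF}. By the choice of $Q$, some $m\in\{1,2,4,\dots,2^{Q-1}\}$ satisfies $\beta_m>(1-\varepsilon)\beta_{2m}$.

Take signs $s_k$ attaining $\beta_m$ and set $a_i=\sum_{k=1}^ms_kv_{(i-1)m+k}$. Since $P$ is spreading, $P(a_i)=\beta_m$ and $P(a_i-a_j)\le\beta_{2m}$. The entries of each $a_j$ sum to $0$, so repeated use of Lemma~\ref{l:average}(i) gives $P(a_i-\widehat a_i)\ge P(a_i)$. Thus \eqref{e:goal} holds with $\rho=\beta_{2m}$.
\end{proof}

\section{Uniform Normal Structure Implies Superreflexivity}\label{s:norm}

\begin{definition}[diametral tuple]
Let $n\ge2$ and $\varepsilon\in\left]0,1\right[$. A tuple $(x_1,\dots,x_n)$ in $X$ is \emph{$\varepsilon$-diametral} if
\[
(\forall i,j)\quad \|x_i-x_j\|\le1\quad\text{and}\quad
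\dist\big(x_i,\conv\{x_k\mid k\ne i\}\big)\ge1-\varepsilon.
\]
\end{definition}

In other words, each vertex is almost a farthest point from every point of the opposite face.

\begin{lemma}\label{l:diametral}
If $X$ contains an $\varepsilon$-diametral $n$-tuple, then $\theta_n(X)\ge(1-\varepsilon)(1-\frac1n)$.
\end{lemma}
\begin{proof}
Let $x=\sum_j\lambda_jx_j$ be a convex combination and choose $i$ with $\lambda_i\le\frac1n$. Then $x_i-x=(1-\lambda_i)(x_i-v)$ for some $v\in\conv\{x_k\mid k\ne i\}$. Hence $\|x_i-x\|\ge(1-\frac1n)(1-\varepsilon)$.
\end{proof}

\begin{theorem}[uniform normal structure implies superreflexivity]\label{t:norm}
Suppose that $X$ is not superreflexive. Then $X$ contains an $\varepsilon$-diametral $n$-tuple for all $n\ge2$ and $\varepsilon\in\left]0,1\right[$. Consequently,
\[
(\forall n\ge2)\quad\theta_n(X)=1-\tfrac1n,
\]
and $X$ does not have uniform normal structure.
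\end{theorem}
\begin{proof}
For each $m$, take a system \eqref{e:James} of length $m$ in $X$. Define a linear map $T_m\colon c_{00}\to X$ by $T_me_l=z_l$ for $l\le m$ and $T_me_l=0$ for $l>m$. The seminorms $a\mapsto\|T_ma\|$ are $1$-Lipschitz on the separable space $(c_{00},\|\cdot\|_1)$, so a subsequence converges pointwise to a seminorm $p\le\|\cdot\|_1$. For fixed $a$ and $k$ and large $m$,
\[
\|T_ma\|\ge\scal{T_ma}{y_k}=\tfrac12\sum_{l\ge k}a(l).
\]
Thus $p$ is a James functional.

Apply Proposition~\ref{p:core} with $\varepsilon/(n-1)$ in place of $\varepsilon$. For a suitable $m$, the points $x_i=T_ma_i$ satisfy $\|x_i-x_j\|<1$ and $\|x_i-\widehat x_i\|>1-\varepsilon/(n-1)$. Let $v=\sum_{j\ne i}\lambda_jx_j$ be a convex combination. Then
\[
x_i-v=(n-1)(x_i-\widehat x_i)-\sum_{j\ne i}(1-\lambda_j)(x_i-x_j),
\]
and hence $\|x_i-v\|\ge(n-1-\varepsilon)-(n-2)=1-\varepsilon$. So the tuple is $\varepsilon$-diametral. Lemma~\ref{l:diametral} and \eqref{e:trivial} give the value of $\theta_n(X)$, and therefore $\theta(X)=1$.
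\end{proof}

We can now remove reflexivity from the hypotheses of Amir's result.

\begin{corollary}[uniform normal structure is a super-property]\label{c:finite}
We have $\theta(X)=\sup_n\theta_n(X)$. Hence $\theta(Y)\le\theta(X)$ for every Banach space $Y$ that is finitely representable in $X$, and equality holds if $Y$ is an ultrapower of $X$.
\end{corollary}
\begin{proof}
Set $\vartheta=\sup_n\theta_n(X)\le\theta(X)\le1$. We may assume $\vartheta<1$, so that $X$ is reflexive by Theorem~\ref{t:norm}. We now argue as in \cite{Amir}. Let $C$ be nonempty and bounded. The sets
\[
\{x\in\overline{\conv}\,C\mid\|x-c\|\le\vartheta\diam C\},\qquad c\in C,
\]
are weakly compact and have the finite intersection property. They therefore have a common point, and continuity of $F_C$ gives $r(C)\le\vartheta\diam C$.

If $Y$ is finitely representable in $X$, then $\theta_n(Y)\le\theta_n(X)$ for every $n$, and we apply the first assertion to $Y$. An ultrapower of $X$ contains $X$ and is finitely representable in it.
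\end{proof}

Inequalities like the one in item (iv) below are studied in \cite{NO}.

\begin{theorem}[characterizations]\label{t:char}
The following are equivalent.
\begin{enumerate}
\item $X$ has uniform normal structure.
\item $\theta_n(X)<1-\frac1n$ for some $n\ge2$.
\item For some $n\ge2$ and $\varepsilon\in\left]0,1\right[$, there is no $\varepsilon$-diametral $n$-tuple in $X$.
\item There is $\eta>0$ such that every finitely valued random vector $\xi$ in $X$, with independent copy $\xi'$, satisfies
\begin{equation}\label{e:variance}
\EE\|\xi-\xi'\|^2\ge(1+\eta)\,\EE\|\xi-\EE\xi\|^2.
\end{equation}
\item Every Banach space finitely representable in $X$ has normal structure.
\end{enumerate}
Moreover, \emph{(iii)} implies \emph{(iv)} with $\eta=\varepsilon^2/(72n^2)$.
\end{theorem}
\begin{proof}
``(i)$\Rightarrow$(ii)'': Take $n$ large. ``(ii)$\Rightarrow$(iii)'': Use Lemma~\ref{l:diametral}.

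``(iii)$\Rightarrow$(iv)'': Suppose that \eqref{e:variance} fails for the stated $\eta$. Normalize so that $\EE\xi=0$ and $\EE\|\xi\|^2=1$. For each value $x$ of $\xi$, choose a unit functional $\phi_x$ with $\scal{x}{\phi_x}=\|x\|$. Set
\[
s=\|\xi\|,\quad s'=\|\xi'\|,\quad d=\|\xi-\xi'\|,\quad t=\scal{\xi-\xi'}{\phi_\xi}.
\]
Then $|t|\le d$ and $\EE(t\mid\xi)=s$. Hence $\EE(ds)\ge\EE(ts)=1$ and $\EE t^2\le\EE d^2\le1+\eta$. It follows that $\EE(t-s)^2\le\eta$ and $\EE(d-s)^2\le\eta$. By symmetry, $\EE(d-s')^2\le\eta$, and so $\EE(s-s')^2\le4\eta$. Since $0\le\EE s\le1$,
\[
\EE(s-1)^2=2-2\EE s\le2-2(\EE s)^2=\EE(s-s')^2\le4\eta.
\]
Altogether, $\EE(t-1)^2\le9\eta$ and $\EE(d-1)^2\le9\eta$.

Take independent copies $\xi_1,\dots,\xi_n$ of $\xi$. By Chebyshev's inequality, with probability at least $1-72n(n-1)\eta/\varepsilon^2>0$ we have
\[
(\forall i\ne j)\quad\|\xi_i-\xi_j\|\le1+\tfrac\varepsilon2\quad\text{and}\quad
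\scal{\xi_i-\xi_j}{\phi_{\xi_i}}\ge1-\tfrac\varepsilon2.
\]
Dividing such a sample by $1+\varepsilon/2$ gives an $\varepsilon$-diametral tuple, contrary to (iii).

``(iv)$\Rightarrow$(i)'': Let $C$ be finite, and let the law of $\xi$ range over the probability measures on $C$. By the minimax theorem,
\[
r(C)^2=\max_\xi\min_{x\in\conv C}\EE\|\xi-x\|^2
\le\max_\xi\EE\|\xi-\EE\xi\|^2\le\frac{(\diam C)^2}{1+\eta}.
\]
Now apply Corollary~\ref{c:finite}. That corollary also gives ``(i)$\Rightarrow$(v)''.

``(v)$\Rightarrow$(iii)'': Suppose that (iii) fails. For each $n\ge2$, take a $\frac1n$-diametral tuple $(x_1^n,\dots,x_n^n)$ with $x_1^n=0$, and set $x_i^n=0$ for $i>n$. In an ultrapower of $X$ along a free ultrafilter on $\NN$, the points $x_i=(x_i^n)_n$ form a set $C$ of diameter $1$. Each of them is at distance $1$ from the convex hull of the others. Every point of $\conv C$ involves only finitely many $x_i$, so $r(C)=1$. This contradicts (v).
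\end{proof}

The second assertion below does not depend on the dimension, so it has content for finite-dimensional spaces too.

\begin{corollary}[renorming]\label{c:renorm}
A Banach space is superreflexive if and only if it has an equivalent norm with uniform normal structure. Furthermore, for every $\vartheta<1$ there is $q\ge2$ such that every Banach space $X$ with $\theta(X)\le\vartheta$ has a norm $|\cdot|$ with $\|\cdot\|\le|\cdot|\le q\|\cdot\|$ whose modulus of convexity is at least $(t/2)^q/q$ for $0<t\le2$.
\end{corollary}
\begin{proof}
If $(x_1,x_2,x_3)$ is $\varepsilon$-diametral, then $x_1-x_2$ and $x_1-x_3$ lie in the unit ball, while their difference and their midpoint have norm at least $1-\varepsilon$. Hence uniformly convex spaces satisfy Theorem~\ref{t:char}(iii). The first assertion now follows from Fact~\ref{f:Pisier} and Theorem~\ref{t:norm}.

Suppose that the second assertion fails for some $\vartheta<1$. For each integer $q\ge2$, choose a counterexample $X_q$. Fix $n$ and $\varepsilon$ with $(1-\varepsilon)(1-\frac1n)>\vartheta$. By Lemma~\ref{l:diametral} and Theorem~\ref{t:char}, all the spaces $X_q$ satisfy \eqref{e:variance} with the same $\eta$. So does their $\ell_2$-sum, which is therefore superreflexive. Renorm the sum by Fact~\ref{f:Pisier} and restrict the new norm to $X_q$. For large $q$, this contradicts the choice of $X_q$.
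\end{proof}

\section{Jung's Inequality for Bregman Distances}\label{s:bregman}

We begin with the analogue of \eqref{e:trivial}. If $\bar c=\sum_i\lambda_ic_i$ is a convex combination of points of $U$, then the definition of $D$ gives
\begin{equation}\label{e:mean}
(\forall x\in U)\quad\sum_i\lambda_iD(c_i,x)=\sum_i\lambda_if(c_i)-f(\bar c)+D(\bar c,x).
\end{equation}

\begin{proposition}\label{p:upper}
Both $\rt_n(f)$ and $\lth_n(f)$ are at most $1-\frac1n$. If $K\ge1$ and $D(x,y)\le KD(y,x)$ for all $x,y\in U$, then both are at most $\frac K{K+1}(1-\frac1n)$.
\end{proposition}
\begin{proof}
Let $C=\{c_1,\dots,c_n\}\subseteq U$. For convex coefficients $\lambda$, set $\bar c=\sum_i\lambda_ic_i$ and
\[
\Phi(\lambda)=\sum_i\lambda_iD(c_i,\bar c)=\sum_i\lambda_if(c_i)-f(\bar c),\qquad
\Psi(\lambda)=\sum_i\lambda_iD(\bar c,c_i).
\]
At a maximizer of $\Phi$, the derivative of $\Phi$ towards the $i$th vertex of the simplex equals $D(c_i,\bar c)-\Phi(\lambda)$ and is nonpositive. Hence $\lr(C)\le\max\Phi$. Each $D(\cdot,c_i)$ is convex and continuous on $\conv C$, so the minimax theorem gives $\rr(C)\le\max\Psi$. By \eqref{e:mean},
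\[
\Phi(\lambda)+\Psi(\lambda)=\sum_{i\ne j}\lambda_i\lambda_jD(c_i,c_j)\le(1-\tfrac1n)\diam_DC.
\]
The first claim follows because $\Phi,\Psi\ge0$. For the second, use $\Phi\le K\Psi$ and $\Psi\le K\Phi$.
\end{proof}

For the lower bound, we find points at which a convex function almost has a corner described by a James functional.

\begin{proposition}\label{p:corner}
Let $Z$ be a Banach space that is not superreflexive, and let $R,\kappa>0$. Let $g\colon Z\to[0,+\infty]$ be convex with $g(0)=0$. Suppose that $g$ is Lipschitz on $2RB_Z$ and that $g(z)\ge\kappa$ when $\|z\|=R$. Let $n\ge2$ and $0<\gamma<1-\frac1n$. Then there are $\rho>0$ and $x_1,\dots,x_n\in Z$ such that, for all $i$ and $j$, we have $\|2x_j-x_i\|<2R$,
\begin{equation}\label{e:second}
g(x_i)-2g(x_j)+g(2x_j-x_i)<\rho,
\end{equation}
and
\begin{equation}\label{e:gap}
\frac1n\sum_kg(x_k)-g\Big(\frac1n\sum_kx_k\Big)>\gamma\rho.
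\end{equation}
\end{proposition}
\begin{proof}
Set $\delta=\kappa/R$. By convexity, $g(z)\ge\delta\|z\|$ when $\|z\|\ge R$. Hence
\begin{equation}\label{e:conj}
(\forall y\in\delta B_{Z^*})\quad g^*(y)=\sup_{\|z\|\le R}\big(\scal zy-g(z)\big)\in[0,\kappa].
\end{equation}

Fix $m\ge2$ and an integer $Q\ge2\kappa m^2$, and take a system \eqref{e:James} of length $m^Q$. For an interval $I$ of indices, let $y_I$ be the mean of the functionals $\delta y_k$, $k\in I$. For $0\le s\le Q$, divide $\{1,\dots,m^Q\}$ into consecutive intervals of length $m^s$, and let $h_s$ be the mean of $g^*(y_I)$ over these intervals.

Since $h_0-h_Q\le\kappa$, some $s<Q$ satisfies $h_s-h_{s+1}\le1/(2m^2)$. Thus some interval $I$ of length $m^{s+1}$, with consecutive subintervals $I_1,\dots,I_m$ of length $m^s$, satisfies
\[
\frac1m\sum_{k=1}^mg^*(y_{I_k})-g^*(y_I)\le\frac1{2m^2}.
\]
By \eqref{e:conj}, there is $b_m\in RB_Z$ with $g(b_m)+g^*(y_I)-\scal{b_m}{y_I}\le1/(2m^2)$. The $m$ numbers $g(b_m)+g^*(y_{I_k})-\scal{b_m}{y_{I_k}}$ are nonnegative, and their mean is at most $1/m^2$. So each is at most $1/m$, and the Fenchel--Young inequality yields
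\begin{equation}\label{e:subgrad}
(\forall z\in Z)(\forall k\le m)\quad g(b_m+z)-g(b_m)\ge\scal z{y_{I_k}}-\tfrac1m.
\end{equation}
Define a linear map $T_m\colon c_{00}\to Z$ by $T_me_l=z_{\max I_l}$ for $l\le m$ and $T_me_l=0$ for $l>m$. Then $\|T_ma\|\le\|a\|_1$ and $\scal{T_ma}{y_{I_k}}=\frac\delta2\sum_{l=k}^ma(l)$.

Now let $m$ vary, and let $L$ be a Lipschitz constant of $g$ on $2RB_Z$. The convex functions $a\mapsto g(b_m+T_ma)-g(b_m)$ vanish at $0$ and are $L$-Lipschitz on $\{a\in c_{00}\mid\|a\|_1\le R\}$. A subsequence converges pointwise on this set to a convex function $G$. By \eqref{e:subgrad},
\[
\frac\delta2\max_k\sum_{l\ge k}a(l)\le G(a)\le L\|a\|_1.
\]
Hence $p(a):=\lim_{t\to0^+}G(ta)/t$ is a James functional.

Choose $\varepsilon\in\left]0,1\right[$ with $(1-\frac1n)(1-\varepsilon)>\gamma(1+\varepsilon)$, and take $a_1,\dots,a_n$ from Proposition~\ref{p:core}. After a common translation, $\sum_ia_i=0$. Then $a_i=(1-\frac1n)(a_i-\widehat a_i)$. Since $1-\varepsilon<p(a_i-\widehat a_i)<1$, we have
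\[
p(a_i)>\gamma(1+\varepsilon)\quad\text{and}\quad|p(a_i)-p(a_j)|<\varepsilon.
\]
Sublinearity now gives
\[
p(a_i)-2p(a_j)+p(2a_j-a_i)\le p(a_i)-p(a_j)+p(a_j-a_i)<1+\varepsilon.
\]
These inequalities are strict and finite in number. Choose first $t>0$ small, and then $m$ large in the subsequence. The points $x_i=b_m+tT_ma_i$, whose mean is $b_m$, then have the required properties with $\rho=t(1+\varepsilon)$.
\end{proof}

\begin{theorem}[a Bregman Jung inequality implies superreflexivity]\label{t:bregman}
Suppose that $f$ has a regular point and that $X$ is not superreflexive. Then
\[
(\forall n\ge2)\quad\rt_n(f)=\lth_n(f)=1-\tfrac1n.
\]
In particular, $\rt(f)=\lth(f)=1$.
\end{theorem}
\begin{proof}
Let $x_0$ be regular. Replacing $f$ by $D(x_0+\cdot\,,x_0)$ only translates the Bregman distance. So we may assume that $x_0=0$, $f\ge0=f(0)$, and $\nabla f(0)=0$. Since $f$ is locally Lipschitz on $U$, there is $R>0$ such that $2RB_X\subseteq U$ and $f$ is Lipschitz on $2RB_X$. Total convexity gives $\kappa:=\inf_{\|x\|=R}f(x)>0$. Fix $0<\gamma<1-\frac1n$. By Proposition~\ref{p:upper}, it suffices to show that both constants are at least $\gamma$.

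\emph{The left constant.}
Apply Proposition~\ref{p:corner} to $g=f$, and call the resulting points $c_1,\dots,c_n$. They form a set $C\subseteq U$. By \eqref{e:mean} and \eqref{e:gap}, $\lr(C)>\gamma\rho$. By the gradient inequality and \eqref{e:second},
\begin{align*}
D(c_i,c_j)&=f(c_i)-f(c_j)+\scal{c_j-c_i}{\nabla f(c_j)}\\
&\le f(c_i)-2f(c_j)+f(2c_j-c_i)<\rho.
\end{align*}
Hence $\lth_n(f)\ge\gamma$.

\emph{The right constant.}
The space $X^*$ is not superreflexive by Fact~\ref{f:James}, and $f^*\ge0=f^*(0)$. Set $\delta=\kappa/R$. Formula \eqref{e:conj}, with $g=f$, shows that $f^*$ is $R$-Lipschitz on $\delta B_{X^*}$. If $\|y\|=\delta/2$ and $t>0$, then
\[
f^*(y)\ge t\delta/2-\sup_{\|x\|\le t}f(x).
\]
The right side does not depend on $y$. It is positive for small $t$, by Fr\'echet differentiability at $0$. So Proposition~\ref{p:corner} applies to $g=f^*$ with radius $\delta/2$. It gives $\rho>0$ and $y_1,\dots,y_n\in X^*$ that satisfy $\|2y_j-y_i\|<\delta$, \eqref{e:second}, and \eqref{e:gap}.

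These conditions persist under small perturbations of the $y_i$. By Fact~\ref{f:BR}, we may thus assume that $y_i\in\partial f(c_i)$ for some $c_i\in X$. Then $f(c_i)\le\scal{c_i}{y_i}$ and $\|y_i\|<\delta$, whereas $f(x)\ge\delta\|x\|$ for $\|x\|\ge R$. Hence $\|c_i\|<R$. It follows that $C:=\{c_1,\dots,c_n\}\subseteq U$, that $y_i=\nabla f(c_i)$, and that
\[
(\forall x\in X)\quad D(x,c_i)=f(x)+f^*(y_i)-\scal x{y_i}.
\]
Averaging over $i$ and using the Fenchel--Young inequality, we obtain
\[
\rr(C)\ge\frac1n\sum_if^*(y_i)-f^*\Big(\frac1n\sum_iy_i\Big)>\gamma\rho.
\]
Finally, $c_j$ is a subgradient of $f^*$ at $y_j$, so
\begin{align*}
D(c_j,c_i)&=f^*(y_i)-f^*(y_j)+\scal{c_j}{y_j-y_i}\\
&\le f^*(y_i)-2f^*(y_j)+f^*(2y_j-y_i)<\rho.
\end{align*}
Therefore $\rt_n(f)\ge\gamma$.
\end{proof}

\begin{remark}
Total convexity cannot be weakened to strict convexity. Every separable $X$ admits a bounded linear injection $T$ into $\ell_2$. The function $f=\frac12\|T\cdot\|_2^2$ is Fr\'echet differentiable and strictly convex, and its Bregman distance is symmetric. By Proposition~\ref{p:upper}, both of its Jung constants are at most $\frac12$.
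\end{remark}

\section{Computing Jung Constants of Separable Bregman Distances}\label{s:examples}

Let $\varphi\colon\RR\to\RX$ be a Legendre function, let $V=\operatorname{int}\dom\varphi$, and let $d$ be its Bregman distance. Set
\[
f_J(x)=\sum_{j=1}^J\varphi(x_j)\quad(x\in\RR^J),\qquad
K=\sup_{s,t\in V,\ s\ne t}\frac{d(s,t)}{d(t,s)}\in[1,+\infty].
\]

\begin{proposition}\label{p:separable}
We have $\sup_J\rt(f_J)=\sup_J\lth(f_J)=K/(K+1)$, where the quotient is read as $1$ if $K=+\infty$.
\end{proposition}
\begin{proof}
Proposition~\ref{p:upper} gives the upper bound. Fix distinct $s,t\in V$ and let $J\ge2$. Let $c_i\in\RR^J$ have $i$th coordinate $s$ and all other coordinates $t$, and set $C=\{c_1,\dots,c_J\}$. Then $\diam_DC=d(s,t)+d(t,s)$. Averaging over $i$ gives
\[
\rr(C)\ge\inf_{u\in\RR}\big(d(u,s)+(J-1)d(u,t)\big).
\]
The right side tends to $d(t,s)$ as $J\to\infty$, because $d(\cdot,t)$ is bounded away from $0$ outside each neighborhood of $t$. By \eqref{e:mean}, we also have $\lr(C)\ge d\big(s,t+(s-t)/J\big)$, which tends to $d(s,t)$. Now take the supremum over $s$ and $t$.
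\end{proof}

\begin{example}
The first three items are the distances whose centers are illustrated in \cite{BMSW}.
\begin{enumerate}
\item \emph{Halved squared Euclidean distance.} Here $K=1$, and the constant $\frac12$ is the square of Jung's constant $1/\sqrt2$.
\item \emph{Kullback--Leibler divergence.} Here $d(s,1)=s\ln s-s+1$ and $d(1,s)=s-1-\ln s$. Letting $s\to+\infty$ gives $K=+\infty$, so no constant below $1$ works in all dimensions.
\item \emph{Itakura--Saito distance.} Here $d(s,1)=s-1-\ln s$ and $d(1,s)=\ln s+1/s-1$. Again $K=+\infty$.
\item \emph{Powers.} Let $\varphi=|\cdot|^q$ with $1<q<+\infty$. Then $d(s,t)$ is comparable to $(|s|+|t|)^{q-2}|s-t|^2$, so $K<+\infty$. By integration and Proposition~\ref{p:upper}, both Jung constants of $\|\cdot\|_q^q$ on $L_q$ are less than $1$.
\end{enumerate}
\end{example}

\begin{remark}
Two questions are not settled here. We do not know whether every superreflexive space carries a function $f$ with a regular point and $\rt(f)<1$. Also, our proof gives no explicit value for the exponent $q$ in Corollary~\ref{c:renorm}.
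\end{remark}

\end{document}
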